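\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\bD}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sv}{\mathsf v}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\ul}{\underline}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
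\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Strong cosmic censorship near Kerr--de~Sitter]{Strong cosmic censorship near slowly rotating Kerr--de~Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $C^2$ formulation of the strong cosmic censorship conjecture for the Einstein vacuum equations with positive cosmological constant in a neighborhood of each slowly rotating Kerr--de~Sitter black hole with non-zero angular momentum. No symmetry is assumed. For all smooth initial data on $\Sph^1\times\Sph^2$ near Kerr--de~Sitter data, the black hole ends at a bifurcate Cauchy horizon across which the metric extends continuously. For a dense $G_\delta$ set of these data, the maximal globally hyperbolic development has no $C^2$ extension. The singularity is produced by gravitational quasinormal modes which decay more slowly than high frequency trapped waves, and which a monodromy argument forces to reach the Cauchy horizon.
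\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A vacuum spacetime with cosmological constant $\Lambda>0$ is a $4$-manifold with a metric $g$ of signature $(-,+,+,+)$ such that
\begin{equation}\label{EqEin}
 \Ric(g)=\Lambda g.
\end{equation}
Initial data $d=(h,k)$ on a $3$-manifold $\Sigma$, subject to the constraint equations, have a unique maximal globally hyperbolic development $\cM(d)$ \cite{CBG}. Penrose's \emph{strong cosmic censorship conjecture} asserts that $\cM(d)$ is inextendible for generic $d$, so that the data determine the entire spacetime.

The Kerr--de~Sitter metrics $g_b$ \cite{Carter} show that genericity is needed. Here $b=(M,\mathbf a)$ consists of the mass and the specific angular momentum. Gluing the slices $\{t=0\}$ of two exterior regions along their bifurcation spheres gives initial data $d_b$ on $\Sigma=\Sph^1\times\Sph^2$. If $a=|\mathbf a|$ is non-zero, $\cM(d_b)$ extends smoothly across a Cauchy horizon inside the black hole.

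Hintz and Vasy \cite{HV18} proved that the exterior region is non-linearly stable when $a$ is small, and put this forward as a step towards settling strong cosmic censorship for $\Lambda>0$. We determine what happens inside the black hole.

\begin{thm}[Strong cosmic censorship for small $a\neq0$; informal version]
All smooth vacuum perturbations of a slowly rotating Kerr--de~Sitter black hole with $a\neq0$ have a Cauchy horizon across which the metric extends continuously. Generic ones admit no extension with a $C^2$ metric, there or anywhere else.
\end{thm}

See Theorem~\ref{ThmMain} for the precise statement. We stress that the data are smooth and that genericity refers to the $C^\infty$ topology. For $\Lambda>0$ this is the delicate case: smooth perturbations decay exponentially, and the decay competes with the exponential blue-shift at the Cauchy horizon. For charged black holes the decay is expected to be able to win \cite{CCDHJ,DRS}.

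\subsection{Main ideas of the proof}

The \emph{first} step is the stability of the Cauchy horizon. We use a double null foliation $(u,v)$ in which the horizon lies at $s=u+v=\infty$ and the null lapse satisfies $\Omega^2\sim e^{-s}$. In the equations for the metric, angular derivatives come with a factor $\Omega^2$. Without them, what remains is a $(1+1)$-dimensional system with a null structure. It is therefore enough to know that angular derivatives grow slowly. This follows by interpolation from a crude energy estimate whose exponential growth rate does not depend on the number of derivatives.

The \emph{second} step identifies the obstruction to extendibility. If $\cM(d)$ has a $C^2$ extension, then curvature is bounded along an open set of incomplete timelike geodesics. We deduce that the ingoing gravitational radiation decays very fast over an open subset of the sphere.

The \emph{third} step shows that this cannot happen on an open set of data. We vary the data so as to excite a quasinormal mode. Two explicit computations are needed. One shows that there are gravitational modes with damping rate \emph{strictly} less than $\nu/2$, where $\nu$ is the Lyapunov exponent of the photon sphere. Such modes lie in the range of the high energy estimates, and hence survive on a dynamical background. The other shows that they are transmitted to the Cauchy horizon: otherwise the radial Teukolsky equation would have reducible monodromy, which its exponents forbid.

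Let $\cD$ be the set of smooth solutions of the constraint equations on $\Sigma$. With the $C^\infty$ topology it is a complete metrizable space. A \emph{$C^j$ extension} of $\cM$ is an isometric embedding onto a proper subset of a connected $4$-manifold with a $C^j$ Lorentzian metric. No field equation is imposed on the extension.

\begin{thm}[Strong cosmic censorship for small $a\neq0$; precise version]\label{ThmMain}
Let $b_0=(M_0,\mathbf 0)$ with $M_0>0$ and $0<9\Lambda M_0^2<1$. For all $b_*$ sufficiently close to $b_0$ with $a_*\neq0$, there is an open neighborhood $\cU\subset\cD$ of $d_{b_*}$ with the following properties.
\begin{enumerate}
\item Let $d\in\cU$. Then $\cM(d)$ contains a spacelike hypersurface $S$ which is crossed by every future incomplete timelike geodesic. The future of $S$ is of the form $\{U,V<0,\ UV\le\eps_0^2\}\times\Sph^2$, with $U,V$ null coordinates, and the metric extends continuously and non-degenerately to $UV=0$.
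\item There is a dense $G_\delta$ subset of $\cU$ for whose elements $\cM(d)$ has no $C^2$ extension.
\end{enumerate}
\end{thm}

\begin{rmk}
The set $\cU$ shrinks as $a_*\to0$, so the theorem does not cover a full neighborhood of Schwarzschild--de~Sitter data. We do not treat Christodoulou's stronger formulation \cite{Chr}, which excludes extensions with $L^2$ Christoffel symbols. Nor do we prove the sharp Sobolev regularity at the horizon conjectured in \cite[\S1.2]{HV18}.
\end{rmk}

\subsection{Previous and related work}

For $\Lambda=0$, Dafermos--Luk \cite{DL} proved the $C^0$ stability of the Kerr Cauchy horizon, building on Luk's weak null singularities \cite{Luk}. Part (1) of Theorem~\ref{ThmMain} is the counterpart for $\Lambda>0$ anticipated in \cite{HV18}. Our proof is much shorter than theirs because of the exponential decay in the exterior. Gurriaran \cite{Gur} and Luk--Sbierski \cite{LS} showed that the Kerr Cauchy horizon becomes singular under assumptions of Price law type. The recent preprints \cite{OAI} prove Baire-generic $C^2$ and $C^1$ future inextendibility near Kerr; they are the closest results to part (2). They concern asymptotically flat data with polynomial tails, a source of late time radiation which is absent here. Generic inextendibility in symmetry classes was proved by Ringstr\"om \cite{Rin09} and Luk--Oh \cite{LO}, among others.

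For $\Lambda>0$, Hintz--Vasy \cite{HV17} related the regularity of linear waves at the Cauchy horizon to the spectral gap, and Costa--Gir\~ao--Nat\'ario--Silva \cite{CGNS} studied the non-linear problem in spherical symmetry. Dafermos--Shlapentokh-Rothman \cite{DSR} proved linear blow-up for generic \emph{rough} data. Dias--Eperon--Reall--Santos \cite{DERS} argued, by geometric optics and numerics, that photon sphere modes should enforce the conjecture on Kerr--de~Sitter. Our proof confirms this mechanism for small $a$.

We borrow several techniques. Interpolation against a top order estimate with a fixed growth rate is due to Rodnianski--Speck and Fournodavlos--Rodnianski--Speck \cite{RS,FRS}, in the study of big bang singularities. The symmetric hyperbolic reduction is Friedrich's \cite{Fri}. The expansion in Lemma~\ref{LemRW} is of the type computed by Dolan--Ottewill \cite{DO}. Lemma~\ref{LemCon}(4) is in the spirit of Arms--Marsden--Moncrief \cite{AMM}.

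\subsection{Outline of the paper}

In \S\ref{SecExt} we collect what is needed away from the Cauchy horizon. Part (1) of Theorem~\ref{ThmMain} is proved in \S\ref{SecInt}. The second step above is carried out in \S\ref{SecGeo}, and the modes are constructed in \S\ref{SecModes}. We prove part (2) in \S\ref{SecProof}.

\section{The Kerr--de~Sitter family and its perturbations}\label{SecExt}

\subsection{Geometry near the Cauchy horizon}\label{SsKdS}

We regard $g_b$ as a stationary metric on $\R_{t_*}\times(0,\infty)_r\times\Sph^2$, smooth across the future event and cosmological horizons, as in \cite[\S3]{HV18}. For small $a\neq0$, the polynomial
\[
 \Delta=(r^2+a^2)(1-\Lambda r^2/3)-2Mr
\]
has four simple roots $r_n<0<r_C<r_e<r_c$. In $r<r_c$ we also use ingoing Kerr coordinates $(\sv,r,\theta,\phi)$; here $\sv-t_*$ is a smooth function of $r$. The Cauchy horizon $r=r_C$ is generated by a Killing field $K=\pa_\sv+\varpi\pa_\phi$ with surface gravity $\kappa$. As $a\to0$, we have $r_C=O(a^2)$ and $\kappa\to\infty$.

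Consider the two null hypersurfaces through the bifurcation sphere of the Cauchy horizon. Let $U$ vanish on one of them and be an affine parameter on the other, and likewise for $V$ with the roles reversed. Extend $U,V$ as solutions of the eikonal equation. Transport $y\in\Sph^2$ from the bifurcation sphere along the generators of $\{V=0\}$, and then along those of the level sets of $U$. This construction is smooth near the sphere and in $b$, and is compatible with the flow of $K$. Hence $K=\kappa(U\pa_U-V\pa_V)$, and the flow extends the coordinates to all small $UV$. For small $\eps_0>0$, put
\[
 U=-\eps_0e^{-u},\quad V=-\eps_0e^{-v},\quad s=u+v,\quad t=v-u,\quad \varrho=\eps_0e^{-s/2}.
\]
Then $K=2\kappa\pa_t$, and $g_b$ takes the form
\begin{equation}\label{EqDN}
 g=-4\Omega^2\,du\,dv+\gamma_{AB}(dy^A-w^Adu)(dy^B-w^Bdu),\qquad\Omega=\varrho e^\varphi .
\end{equation}
By $K$-invariance and smoothness in $(U,V)$, the quantities
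\begin{equation}\label{EqKdSSmooth}
 \gamma,\quad\varphi,\quad\varrho^{-2}w,\quad\varrho^{-2}(r-r_C),\quad\sv-v/\kappa,\quad(\theta,\phi-\varpi\sv)\in\Sph^2
\end{equation}
are smooth functions of $(\varrho^2,y,b)$. The last is a diffeomorphism in $y$. We write $\iota_b$ for the parameterization by $(t,y)\in\R\times\Sph^2$ of the spacelike hypersurface $\{s=0\}$.

\subsection{The exterior region}

Let $\cE=\{t_*\ge0,\ r_e-\eps_M\le r\le r_c+\eps_M\}$, with $r_e,r_c$ those of $b_0$, and let $\Sigma_0=\cE\cap\{t_*=0\}$. On $\cE$, the notation $f=O(e^{-\beta t_*})$ means $e^{\beta t_*}f\in H^\infty$; this implies pointwise bounds for all derivatives. Let $\Upsilon(g)$ be the wave map gauge 1-form relative to $g_{b_0}$.

\begin{thm}[{\cite[Theorem 11.2]{HV18}}]\label{ThmHV}
There is $\alpha>0$ such that the following holds for $b_*$ near $b_0$. Smooth vacuum data on $\Sigma_0$ near those of $g_{b_*}$ are attained by a solution $g$ of \eqref{EqEin} on $\cE$ with $g-g_b=O(e^{-2\alpha t_*})$ for some $b$, and with $\Upsilon(g)=\Upsilon(g_b)$ for large $t_*$. The pair $(b,g-g_b)$ is a smooth function of the data, and equals $(b_*,0)$ for the data of $g_{b_*}$.
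\end{thm}

In \cite{HV18}, the gauge near $\Sigma_0$ is centered at $b_0$. The last assertion requires centering it at $b_*$, that is, using $g_{b_*,b}$ and $i_{b_*}$ from \cite[\S3.6]{HV18}. This changes the equation by small terms supported in $t_*\le2$, and does not affect the proof.

Let $\nu=\sqrt{1-9\Lambda M_0^2}/(3\sqrt3M_0)$. Decreasing $\alpha$, we assume $\alpha<\nu/20$. Let $L_g$ be the linearization at $g$ of the gauge-fixed Einstein operator of \cite{HV18}. Write $L_b=L_{g_b}$, and let $\widehat L_b(\sigma)$ be its action on tensors with time dependence $e^{-i\sigma t_*}$.

\begin{thm}[\cite{Vasy,Dya,HV18}]\label{ThmLin}
\begin{enumerate}
\item The family $\widehat L_b(\sigma)^{-1}$ is meromorphic on smooth tensors, with finite-dimensional spaces of resonant states. The same holds for any stationary operator on a vector bundle with the principal symbol of $\Box_{g_b}$.
\item Let $\beta<\nu/2$. For $b$ near $b_0$, there are finitely many resonances in $\Im\sigma\ge-\beta$. On horizontal lines in this half plane which avoid the resonances of $L_{b_0}$, the inverse $\widehat L_b(\sigma)^{-1}$ is polynomially bounded in $\sigma$ on all sufficiently high order Sobolev spaces, uniformly in $b$. The total space of resonant states between two such lines depends continuously on $b$. The same holds inside a circle avoiding the resonances of $L_{b_0}$.
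\item There is $\rho_0<0$ such that, if $g-g_b=O(e^{-\alpha t_*})$ is small, all smooth solutions of $L_g\dot g=0$ are $O(e^{-\rho_0t_*})$, with uniform estimates in terms of their Cauchy data.
\end{enumerate}
\end{thm}

See \cite[Theorem 5.4, Propositions 5.11 and 5.19]{HV18}. The value $\nu/2$ is that of \cite[Theorem 1]{Dya}. It is available because the subprincipal bound at the trapped set holds with an arbitrarily small constant; see \cite[Theorem 4.4 and Remark 5.1]{HV18}.

\subsection{A hypersurface inside the black hole}

Fix $b_*$ with $a_*\neq0$, and put $\hat\alpha=\alpha/(2\kappa(b_*))$.

\begin{prop}\label{PropS}
Fix a small $\eps_0$. For $d$ near $d_{b_*}$, the development $\cM(d)$ contains two copies of $\cE$, with final parameters $b_\pm(d)$, and a spacelike hypersurface $S\cong\R_t\times\Sph^2$ depending smoothly on $d$, such that:
\begin{enumerate}
\item For large $\pm t$, $S$ is parameterized by $\iota_{b_\pm}$ in the respective exterior coordinates. On $\pm t\ge0$, each derivative of the difference between the data on $S$ and those induced by $g_{b_\pm}$ is bounded by $\eps e^{-\hat\alpha|t|}$, where $\eps\to0$ as $d\to d_{b_*}$.
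\item Every future incomplete timelike geodesic crosses $S$.
\end{enumerate}
\end{prop}

\begin{proof}
By Cauchy stability, $d$ induces data on one copy of $\Sigma_0$ for each of the two exterior regions. Apply Theorem~\ref{ThmHV} to both. Since $r$ is a time function in $r_C<r<r_e$, we may continue the solutions of the gauge-fixed equation, for large $t_*$, down to any fixed $r_1>r_C$. This is an evolution for a finite time, with finite speed of propagation and $t_*$-independent bounds. Local well-posedness on unit cells therefore preserves the decay and the smooth dependence on $d$. Choose $r_1$ so that the enlarged domain contains the image of $\iota_{b_\pm}$ for large $\pm t$. The rest of $S$ is compact; we obtain it from Cauchy stability and join the pieces with a cutoff. This proves (1).

The same construction beyond the cosmological horizon gives a cylinder $\{r=R\}$, with $R$ large, on which the data are uniformly close to Kerr--de~Sitter data. Causal geodesics crossing it are future complete by Ringstr\"om's localized stability theorem for de~Sitter space \cite[Theorem 2]{Rin08}; see also \cite{FS,HV24}.

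It remains to consider a timelike geodesic which stays in $\cE$ as $t_*\to\infty$. Let $p$ be its momentum. The conserved quantities of $g_b$, including Carter's, give a function $N(p)$ comparable to $1+|p'|$, where $p'$ comprises all components other than $p_r$. For $g$ we have $dN/dt_*=O(e^{-\alpha t_*}|p|)$. The mass shell relation gives $\Delta p_r^2=O(N|p|+e^{-\alpha t_*}|p|^2)$. So if $|p_r|\ge CN$ with $C$ and $t_*$ large, then $r$ is close to a horizon, where $|p_r|$ decreases by the red-shift effect. Hence the logarithmic derivative of $\max(|p_r|,CN)$ is bounded above by a multiple of $e^{-\alpha t_*}$. Thus $p$ is bounded, and the geodesic is complete.
\end{proof}

\subsection{The constraint equations}

Write the constraints as $\cC(d)=0$. The kernel of $(D_d\cC)^*$ consists of the Killing initial data (KIDs) of $d$. On a connected set it has dimension at most $10$, and its elements obey unique continuation.

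\begin{lemma}\label{LemCon}
\begin{enumerate}
\item If $d\in\cD$ has no KIDs, each element of $\ker D_d\cC$ is tangent to a smooth curve in $\cD$.
\item On a compact connected domain with smooth boundary, let $f$ be smooth, supported in the interior, and orthogonal to the KIDs. Then $D_d\cC(\dot d)=f$ has a smooth solution vanishing to infinite order at the boundary.
\item If $d_j\to d$ in $C^\infty(\Sigma_0)$ and $D_d\cC(\dot d)=0$, then there are $\dot d_j\to\dot d$ with $D_{d_j}\cC(\dot d_j)=0$.
\item Data without KIDs are dense in a neighborhood of $d_{b_*}$ in $\cD$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) see \cite{Mon}, and for (2) see \cite{CS,CD}. For (3), extend the data to a closed manifold. There $D\cC(D\cC)^*$ is elliptic in the sense of Douglis--Nirenberg. By unique continuation, its range has a complement consisting of sections supported outside $\Sigma_0$. Adjoining this complement makes the operator surjective, with right inverses which are uniformly bounded for nearby data. Use them to remove $D_{d_j}\cC(\dot d)=o(1)$ on $\Sigma_0$.

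We prove (4). A non-zero Killing field of $\cM(d_{b_*})$ is tangent to the bifurcation spheres of the event and cosmological horizons. It does not vanish on both, since their angular velocities differ. So it is spacelike somewhere on $\Sigma$. By compactness, the same holds for the Killing fields of nearby $d$; let $\mathfrak k$ be the space of these. It follows that finitely many functionals $q_j(\xi)=g(\xi,k_j)$, with $k_j$ future null vectors at distinct points of $\Sigma$, generate $\mathfrak k^*$ as a convex cone.

By Lyapunov--Schmidt reduction, solutions near $d$ correspond to zeros of a smooth map $Q\colon\ker D_d\cC\to\mathfrak k^*$. It vanishes to second order at $0$, with quadratic part $Q_2(x)(\xi)=\frac12\int\xi\cdot D^2\cC(x,x)$. A zero at which $DQ$ is surjective has no KIDs. The form $Q_2$ is continuous on $H^1\times L^2$. Consider wave packets
\[
 x_j=\bigl(N^{-1}\chi_jA_j\cos(Nz_j),\ \pm\tfrac12\chi_jA_j\sin(Nz_j)\bigr),\qquad N\to\infty.
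\]
Here $\chi_j$ is a bump function near the base point of $k_j$, $dz_j$ is the unit spatial direction of $k_j$ at that point, and $A_j$ is tracefree and transverse to $dz_j$. The sign is chosen so that the packet moves along $k_j$. Since $D_d\cC(x_j)\to0$ in $H^{-1}$, a correction which is $o(1)$ in $H^1\times L^2$ puts $x_j$ into $\ker D_d\cC$. Averaging the oscillations shows that $Q_2(\sum c_jx_j)$ tends to a non-zero multiple of $\sum c_j^2q_j'$. Here $q_j'$ is, after normalizing $\chi_j$, as close to $q_j$ as we wish. This limit has a zero with all $c_j\neq0$, at which its differential is surjective. By the implicit function theorem, $Q_2$ has such a regular zero for large $N$, and then $Q$ has regular zeros arbitrarily close to $0$.
\end{proof}

\section{Stability of the Cauchy horizon}\label{SecInt}

We now solve \eqref{EqEin} to the future of $S$, and then prove a weighted estimate for the linearized equations near timelike infinity.

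\subsection{The equations in double null gauge}

Set $v=-u=t/2$ on $S$, extend $u,v$ as solutions of the eikonal equation, and transport $y$ along the generators of the level sets of $u$. The metric then has the form \eqref{EqDN}. As in \cite[Chapter 1]{Chr}, let $D,\ul D$ be the projected Lie derivatives along $L=\pa_v$ and $\ul L=\pa_u+w$. Put
\[
 X=\tfrac12D\gamma,\quad\ul X=\tfrac12\ul D\gamma,\quad\omega=D\log\Omega,\quad\ul\omega=\ul D\log\Omega,\quad\psi=(\gamma,\varphi).
\]
Let $\eta,\ul\eta$ be the torsion 1-forms, so that $\eta+\ul\eta=2d_y\varphi$. Let $e$ be a bundle isometry from the round $T\Sph^2$ to $(T\Sph^2,\gamma)$, positive definite on $S$ and parallel along $L$. Locally, $e$ is an orthonormal frame $e_A$.

We use the equations in two forms. The first consists of the null structure equations, with curvature eliminated from \eqref{EqLow1}--\eqref{EqLow2} by the Gauss and Codazzi equations:
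\begin{gather}
 \ul DD\psi=Q_1(X,\ul X)+\Omega^2F_1,\qquad D\ul D\psi=Q_2(X,\ul X)+\Omega^2F_2,\label{EqLow1}\\
 D\eta=\operatorname{div}X-d_y\tr X+(\tr X)\ul\eta,\quad Dw=-2\Omega^2(\eta-\ul\eta)^\sharp,\quad De=-X^\sharp e,\label{EqLow2}\\
 DX=2\omega X+X\times X-R(L,\cdot,L,\cdot).\label{EqRiccati}
\end{gather}
Here the $Q_i$ are bilinear, with coefficients smooth in $\gamma$. The $F_i$ are smooth functions of $\pa_y^{\le2}\psi$ and $\pa_y^{\le1}\eta$, and they contain all occurrences of $\Lambda$. There is an equation for $\ul D\,\ul\eta$ analogous to that for $D\eta$. We write $Y=(\psi,w,\eta,e)$.

The second form is a symmetric hyperbolic system \cite{Fri}. Let $\mathfrak a$ be the 1-form by which the connection on the spheres' tangent bundle, pulled back by $e$, differs from the round connection $\nabla$. Thus $\mathfrak a(L)=0$. Let $\Phi$ consist of
\[
 \varphi,\ w,\ e;\qquad X,\ \ul X,\ \omega,\ \ul\omega,\ \Omega\eta,\ \Omega\ul\eta,\ \mathfrak a(\Omega e_A),\ \mathfrak a(\ul L);\qquad\Omega^2W,
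\]
where tensors are expressed in the frame $e$, and $W$ denotes the components of the Weyl tensor in the frame $(\Omega^{-1}L,\Omega^{-1}\ul L,e_A)$.

Each unknown in the first two groups satisfies a transport equation whose right hand side contains no derivatives. The transport is along $\ul L$ for $\ul X,\omega,\Omega\ul\eta$, and along $L$ for the others. The Bianchi equations are symmetric hyperbolic for $W$. All these equations are homogeneous under constant rescalings of $(g,\Lambda^{-1})$. Moreover, the derivatives of $\log\Omega$ along $L,\ul L,\Omega e_A$ are linear in $\Phi$. So no negative powers of $\Omega$ occur, and after a constant linear change of unknowns we obtain
\begin{equation}\label{EqHyp}
 \pa_s\Phi+B\pa_t\Phi+B^A\nabla_A\Phi=G(\varrho,\Phi).
\end{equation}
Here $G$ is smooth, $B$ is a constant symmetric matrix with $|B|\le1$, and $B^A$ is symmetric and linear in $(w^A,\Omega e^A)$. Equation \eqref{EqRiccati}, its counterpart for $\ul X$, and the Gauss, Codazzi and Ricci equations give
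\begin{equation}\label{EqAlg}
 \Phi=H(\varrho,\pa^{\le2}Y)
\end{equation}
with $H$ smooth. Here and below, $\pa$ denotes any derivative in $(u,v,y)$.

We write $Z=(\Phi,Y)$. On $S$, this is a local, translation-invariant function of the data. Let $Z^\pm$ be the $t$-independent solutions given by $g_{b_\pm}$. Let $Y_*(y)$ be the value of $Y$ for $g_{b_*}$ at $\varrho=0$.

\subsection{Non-linear estimates}

\begin{thm}\label{ThmInt}
There is $c>0$ such that for all small $\eps_0$, and all $d$ sufficiently close to $d_{b_*}$, the development of $S$ exists in the gauge \eqref{EqDN} for all $s\ge0$, and
\begin{equation}\label{EqIntEst}
\begin{gathered}
 |\pa^{\le4}(Y-Y_*)|\lesssim\eps_0,\\
 |\pa^{\le5}D\psi|\lesssim e^{-c|v|}+e^{-s},\qquad|\pa^{\le5}(\ul D\psi,w)|\lesssim e^{-c|u|}+e^{-s}.
\end{gathered}
\end{equation}
In the wedge $\{t\ge2s\ge0\}$, all derivatives of $Z-Z^+$ are $O(e^{-cs})$.
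\end{thm}

\begin{proof}
Suppose that the solution exists for $s<s_*$, with
\begin{equation}\label{EqBoot}
 |\pa^{\le3}(Y-Y_*)|\le\eps_0^{1/2}.
\end{equation}
By \eqref{EqAlg}, $\Phi$ is then bounded in $C^1$. Constants below are independent of $\eps_0$ and $s_*$.

\emph{Step 1: high derivatives.} Fix $(s_1,t_1)$, and let $\|\cdot\|$ be the $L^2$ norm on $\{s\}\times\{|t-t_1|\le1+s_1-s\}\times\Sph^2$. Let $\pa'$ denote derivatives in $(t,y)$, and let $\delta=\|w\|_{C^1}+\varrho$. We claim that
\begin{equation}\label{EqTop}
 \frac{d}{ds}\|\pa'^j\Phi\|\le(A+C_j\delta^{1/j})\|\pa'^j\Phi\|+C_j\bigl(\|\Phi\|_{H^{j-1}}+1+s_1\bigr)
\end{equation}
with $A$ \emph{independent of $j$}. Indeed, the boundary terms have a good sign since $|B|\le1$. The terms $G'(\Phi)\pa'^j\Phi$, $(\pa'^jw)\nabla\Phi$ and $(\nabla_AB^A)\pa'^j\Phi$ account for $A$. By the Gagliardo--Nirenberg inequalities, the other terms from $G$ are bounded by $C_j(\|\Phi\|_{H^{j-1}}+1+s_1)$. The other terms from $B^A$ are bounded by $C_j\delta^{1/j}(\|\Phi\|_{H^j}+1+s_1)$.

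Fix a large $N$, and then take $\eps_0$ so small that $C_j\delta^{1/j}\le1$ for $j\le N+2$. Take $d$ so close to $d_{b_*}$ that these derivatives are uniformly bounded on $S$. Sobolev embedding gives
\begin{equation}\label{EqCrude}
 |\pa'^{\le N}\Phi|\le C_Ne^{A_1s},\qquad|\pa'^{\le N}\eta|\le C_N\varrho^{-1}e^{A_1s},
\end{equation}
with $A_1$ independent of $N$. Interpolate this with the boundedness of $\Phi$ and $\eta$, and express $s$-derivatives using \eqref{EqHyp} and \eqref{EqLow2}. For $N$ large we get $|\pa^{\le10}Y|\lesssim\varrho^{-1/C}$ with $C$ as large as we wish. Thus
\begin{equation}\label{EqSource}
 |\pa^{\le6}(\Omega^2F_i)|+|\pa^{\le6}Dw|\lesssim\varrho .
\end{equation}

\emph{Step 2: comparison with Kerr--de~Sitter.} The difference $\Phi-\Phi^\pm$ solves a linear symmetric hyperbolic system with bounded coefficients. Its $L^2$ norm on a unit cell in $\pm t\ge0$ is therefore $O(\eps e^{-\hat\alpha|t|+A_2s})$, with $\eps$ as in Proposition~\ref{PropS}. Interpolation with \eqref{EqCrude} gives
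\[
 |\pa^{\le8}(Y-Y^\pm)|\lesssim\eps_0^{-1}\eps^{1/2}e^{-\hat\alpha|t|/2+A_3s}.
\]
Take $0<c<1/4$ so small, and then $\eps\ll\eps_0$ so small, that
\begin{equation}\label{EqBelow}
 |\pa^{\le8}(Y-Y^\pm)|\lesssim\eps_0e^{-2c|t|}\quad\text{for }s\le2c|t|.
\end{equation}
By \eqref{EqKdSSmooth}, this proves \eqref{EqIntEst} for $s\le2c|t|$. It also gives $|\pa^{\le6}(D\psi,\ul D\psi,w)|\lesssim\varrho$ on the spacelike hypersurface $s=2c|t|$.

\emph{Step 3: transport estimates.} In the remaining region $s\ge2c|t|$ we have $|u|,|v|\le s/(2c)$. Hence $\varrho\le\eps_0e^{-c|u|}$ and $\varrho\le\eps_0e^{-c|v|}$ there. Integrating \eqref{EqSource} in $v$ from $s=2c|t|$ gives $|\pa^{\le6}w|\lesssim\eps_0e^{-c|u|}$. Let
\[
 P=\sup e^{c|v|}|\pa^{\le5}D\psi|,\qquad\ul P=\sup e^{c|u|}|\pa^{\le5}\ul D\psi|,
\]
the suprema being taken over the part of this region below a given value of $s$. While $P\le1$, integration in $v$ bounds $\pa^{\le5}\psi$. Differentiate \eqref{EqLow1} up to five times. Integrate the first equation along $\ul L$ and the second along $L$, starting from $s=2c|t|$. Commutators with $\ul D$ are bounded by $|\pa^{\le6}w||\pa^{\le5}D\psi|$. Since $e^{-c|u|}$ and $e^{-c|v|}$ are integrable, we obtain
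\[
 P+\ul P\lesssim\eps_0+\eps_0P+P\ul P.
\]
By continuity, $P+\ul P\lesssim\eps_0$. Integrating $D\psi$ and \eqref{EqLow2} in $v$ now gives \eqref{EqIntEst}, which improves \eqref{EqBoot}.

The $C^1$ bound for \eqref{EqHyp} implies uniform bounds for all derivatives on $s<s_*$ if $s_*$ is finite. Local existence for \eqref{EqEin} and for the eikonal equation then continues the solution. So $s_*=\infty$.

\emph{Step 4: the wedge.} Here $u\le-s/2$. The integration in $v$ just performed, together with \eqref{EqBelow}, gives $|\pa^{\le4}(Y-Y^+)|\lesssim e^{-c|u|}$. Also $\delta$ decays exponentially in $s$. Thus \eqref{EqTop} gives \eqref{EqCrude} in the wedge for \emph{all} $N$, with the same $A_1$. Interpolation finishes the proof, after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}(1)]
The region $\{s\ge0\}$ is globally hyperbolic with Cauchy surface $S$. By maximality it is part of $\cM(d)$. A causal curve on which $s\to\infty$ has a non-compact part of $S$ in its past, so it has no endpoint in $\cM(d)$. Hence this region is the whole future of $S$.

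By \eqref{EqLow2}, the limit $w_\infty(u)=\lim_{v\to\infty}w$ exists, and $w-w_\infty=O(\varrho^2)$. Change the angular coordinates by the flow of $\pa_u+w_\infty$, which converges in $C^3$ as $u\to\infty$. In the new coordinates,
\[
 g=-4e^{2\varphi}dU\,dV+\gamma_{AB}(dy^A-\tilde w^AdU)(dy^B-\tilde w^BdU),
\]
where $\tilde w=(w-w_\infty)/|U|$. By \eqref{EqIntEst} and the equations for $D\eta$ and $\ul D\,\ul\eta$, the quantities $\psi$ and $\eta$ extend continuously to $UV=0$. So does $\tilde w$, since $\pa_V\tilde w=-2e^{2\varphi}(\eta-\ul\eta)^\sharp$ and $\tilde w=0$ at $V=0$. Proposition~\ref{PropS}(2) completes the proof.
\end{proof}

\subsection{Linear estimates near timelike infinity}

With $\kappa=\kappa(b_+)$, put
\[
 \tau=\frac{t-2s}{2\kappa},\qquad\cW=\{s\ge0,\ \tau\ge\tau_0\},
\]
where $\tau_0$ is large. Then $\tau-t_*$ is bounded on $S\cap\cW$, and $\tau$ decreases along future causal curves. For $\beta\ge0$, let $\cK^\beta$ be the space of functions on $\cW$ all of whose derivatives are $O(e^{-\beta\tau+\delta s})$ for every $\delta>0$. Note that $\cK^\beta\cdot\cK^{\beta'}\subset\cK^{\beta+\beta'}$.

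Write $\mathscr E(Z)=0$ for the collection \eqref{EqLow1}, \eqref{EqLow2}, \eqref{EqHyp}, \eqref{EqAlg}, together with the relation expressing $\gamma$ in terms of $e$.

\begin{lemma}\label{LemLinInt}
Let $\mathscr L$ be the linearization of $\mathscr E$ at $Z$, or at $Z^+$, or its average over the segment joining them. Suppose that $\mathscr L\dot Z\in\cK^\beta$, and that $\dot\Phi$ and its derivatives along $S$ are $O(e^{-\beta\tau})$. Then $\dot Z\in\cK^\beta$, with uniform estimates.
\end{lemma}

\begin{proof}
Let $\rho$ be the infimum of all $\rho'>0$ such that every derivative of $\dot Y$ is $O(e^{-\beta\tau+\rho's})$. In $\cW$, all derivatives of the coefficients of the linearization of \eqref{EqHyp} are bounded, and those of $B^A$ are $O(e^{-cs})$. So the energy estimate has a growth rate independent of the number of derivatives. Since $\dot Y$ is obtained from $\dot\Phi$ with at most a factor of $\varrho^{-1}$, we get $\rho<\infty$.

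In $\cW$, the quantities $D\psi,\ul D\psi,w,\Omega^2$ are $O(e^{-cs})$ with all derivatives. The linearizations of \eqref{EqLow1}--\eqref{EqLow2} therefore read
\[
 \pa_u\pa_v\dot\psi=R_1,\qquad\pa_v\dot w=R_2,\qquad\pa_v(\dot\eta,\dot e)=O(1)\,\pa_y^{\le1}\pa_v\dot\psi+R_3,
\]
where $R_i\in O(e^{-cs})\pa^{\le2}\dot Y+\cK^\beta$. Differentiate these equations any number of times, and integrate them from $S$ in the order given. This shows $\rho\le\max(\rho-c,0)$, so $\rho=0$. Finally, \eqref{EqAlg} gives $\dot\Phi\in\cK^\beta$.
\end{proof}

Applying the lemma to $\dot Z=Z-Z^+$ gives
\begin{equation}\label{EqTail}
 Z-Z^+\in\cK^\alpha .
\end{equation}

\section{Timelike geodesics and ingoing radiation}\label{SecGeo}

We parameterize unit timelike geodesics by their spatial velocity in $T\Sigma$. Along such a geodesic, with tangent $T$, we measure tensors by the parallel Riemannian metric $g+2T^\flat\otimes T^\flat$. For a non-empty open set $\Gamma\subset T\Sigma$ and $n\in\mathbb N$, define $\cF(\Gamma,n)$ as follows. It is the set of $d\in\cU$ such that all future geodesics with initial velocity in $\Gamma$ have length at most $n$, and the curvature tensor has norm at most $n$ along them. By Cauchy stability, $\cF(\Gamma,n)$ is closed in $\cU$.

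\begin{lemma}\label{LemGeo}
Along a unit timelike geodesic in $\{s\ge0\}$ with proper time $\varsigma$, the angular momentum $p_y$ is bounded, and $dU/d\varsigma$, $dV/d\varsigma$ are bounded above and below by positive constants. The bounds are locally uniform in the geodesic and in $d$.
\end{lemma}

\begin{proof}
The Hamiltonian is $-\frac12\Omega^{-2}p(L)p(\ul L)+\frac12|p_y|^2$. With $\mu^2=1+|p_y|^2$, we have
\[
 \frac{du}{d\varsigma}=-\frac{p(L)}{2\Omega^2},\qquad\frac{dv}{d\varsigma}=-\frac{p(\ul L)}{2\Omega^2},\qquad p(L)p(\ul L)=\Omega^2\mu^2 .
\]
In particular $\mu\,d\varsigma\le\Omega\,ds$. Hamilton's equations give $d\log\mu=O(\Omega)\,ds+O(|\pa^{\le1}w|)\,du$, where we may use the round metric in $\mu$. This is integrable by \eqref{EqIntEst}. They also give
\[
 d\log|p(L)|=\bigl(2\omega+O(|X|)\bigr)dv+O(\Omega)\,ds .
\]
Since $2\omega+1=2D\varphi$ and $X$ are integrable in $v$, we get $|p(L)|\asymp e^{-v}$. Hence $|p(\ul L)|\asymp e^{-u}$, and the claim follows.
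\end{proof}

\begin{lemma}\label{LemExt}
If $\cM(d)$ has a $C^2$ extension, then $d$ lies in some $\cF(\Gamma,n)$, or in its analogue for the past direction, with $\Gamma$ in a fixed countable basis.
\end{lemma}

\begin{proof}
Some timelike geodesic leaves $\cM(d)$ in the extension. Indeed, take a boundary point $x$ and a nearby $x'\gg x$. If $x'\in\cM(d)$, join it to $x$. Otherwise join $x'$ to a point of $\cM(d)$ near $x$.

Say this geodesic is future directed, with length $\varsigma_0$ in $\cM(d)$ measured from $\Sigma$. It crosses $S$. By Lemma~\ref{LemGeo}, the length remaining at a point in $\{s\ge0\}$ is comparable to $\min(|U|,|V|)$. So nearby geodesics have length at most $\varsigma_0+o(1)$. In the extension they exist slightly beyond time $\varsigma_0$, with tangents in a compact set. Hence the curvature is uniformly bounded along them.
\end{proof}

\begin{prop}\label{PropRad}
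Let $d\in\cF(\Gamma,n)$. After possibly interchanging the two ends of $S$, there is a non-empty open set $\mathcal O\subset\Sph^2$ with the following property. Let $d_\lambda$ be a smooth curve in $\cF(\Gamma,n)$ with $d_0=d$. Let $S_\lambda$ be a smooth family of hypersurfaces as in Proposition~\ref{PropS}(1), with $S_0=S$. Then, uniformly for small $\lambda$,
\begin{equation}\label{EqNoRad}
 |X_\lambda|\lesssim e^{-s}\quad\text{in }\cW\cap\{y\in\mathcal O\}.
\end{equation}
\end{prop}

\begin{proof}
Shrink $\Gamma$ so that Lemma~\ref{LemGeo} holds uniformly. A geodesic ending at $U=V=0$ crosses each spacelike hypersurface $\{U+V=-\delta\}$, with $\delta$ small. That hypersurface has volume $O(\delta)$, and the velocity relative to its normal is bounded. By Liouville's theorem, such geodesics form a null set. Interchanging the ends if necessary, and with them the roles of $u$ and $v$, we may thus assume that some geodesic in $\Gamma$ ends at $V=0$ with $u=u_0$ finite.

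Near this geodesic use $V$ as the time variable. The reduced Hamiltonian is a constant multiple of
\[
 e^{-u+2\varphi}(1+|p_y|^2)/(p_u+w\cdot p_y).
\]
By \eqref{EqIntEst}, it is bounded in $C^2$ with respect to $(u,y,p_u,p_y)$, uniformly up to $V=0$. So its flow up to $V=0$ is a homeomorphism onto an open set, depending continuously on $\lambda$. There is therefore an open set $\mathcal O_1$ such that, for small $\lambda$, each point $(u_0,y)$ with $y\in\mathcal O_1$ is the endpoint of a geodesic in $\Gamma$. That geodesic stays within $O(e^{-v})$ of $(u_0,y)$.

By Lemma~\ref{LemGeo}, the vectors $e^vL$ and $e_A$ have bounded norm along it. Hence $R(L,e_A,L,e_B)=O(e^{-2v})$ there. This component of $\Phi$ has bounded derivatives, so it is $O(e^{-v})$ at $(u_0,v,y)$. In \eqref{EqRiccati} we have $2\omega=-1+O(e^{-cv})$ and $X=O(e^{-cv})$. Integration gives $X(u_0,v,y)=O(ve^{-v})$ for $y\in\mathcal O_1$.

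Now integrate \eqref{EqLow1} backwards along $\ul L$. The coefficients $\ul X$ and $\pa w$ are integrable in $u$, and $\Omega^2F_1=O(e^{-s})$. So $|X|\lesssim ve^{-v}+e^{-s}$ on the integral curves through $\{u_0\}\times\mathcal O_1$. In $\cW$ we have $v\ge3s/2$, so this bound is $O(e^{-s})$. Finally, as $s\to\infty$ in $\cW$, the map taking $y$ to the position of the integral curve at $u_0$ converges uniformly. Its limit is the flow of $\pa_u+w_\infty$ from $-\infty$ to $u_0$, a homeomorphism depending continuously on $\lambda$. Let $\mathcal O$ be relatively compact in the preimage of $\mathcal O_1$.
\end{proof}

\section{Radiating quasinormal modes}\label{SecModes}

Let $\mathsf l$ be $\Delta$ times the outgoing Kinnersley principal null vector of $g_b$, and let $\mathsf m$ be the complex null vector of the same frame. For a linearized solution $h$ on $g_b$, with linearized Weyl tensor $\dot W$, put
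\[
 \Psi(h)=\dot W(\mathsf l,\mathsf m,\mathsf l,\mathsf m).
\]
This is Teukolsky's spin $+2$ scalar, normalized to be smooth across the future event horizon. It vanishes on Lie derivatives of $g_b$. In this section linearized solutions are complex-valued.

\subsection{Modes of Schwarzschild--de~Sitter space}

\begin{lemma}\label{LemRW}
Let $P=(1-9\Lambda M_0^2)/3$. For large $\ell$, the Regge--Wheeler equation on $g_{b_0}$ has a non-zero solution $\psi_0=e^{-i\sigma_0t_*}f_0(r)$, smooth across both future horizons, with $\Re\sigma_0=\nu\ell+O(1)$ and
\[
 \Im\sigma_0=-\frac\nu2+\frac{\nu P(582-155P)}{864(\ell-1)(\ell+2)}+O(\ell^{-3}).
\]
In particular, $\Im\sigma_0>-\nu/2$.
\end{lemma}

\begin{proof}
Rescale so that $M_0=1/3$; then $\nu^2=P$. Put $z=r^{-1}-1$ and $\lambda^2=(\ell-1)(\ell+2)$. Let $f=z(1+2z/3)^{1/2}$ and $p=\Delta/r^4=P-f^2$. The equation is
\[
 -(p\pa_z)^2\psi_0+p(\lambda^2-2z)\psi_0=\sigma^2\psi_0 .
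\]
In the tortoise coordinate, this is a semiclassical Schr\"odinger equation with parameter $\lambda^{-1}$. Its principal potential $p$ is analytic and exponentially decaying, and has a single critical point, a non-degenerate maximum. We apply Sj\"ostrand's theorem on barrier top resonances \cite{Sjo}, by means of the complex scaling of S\'a Barreto--Zworski \cite{SBZ}. (Their potential differs from ours only in the term of relative order $\lambda^{-2}$, which has the same analyticity and decay.) It gives a simple resonance with a complete expansion
\[
 \sigma_0^2\sim P(\lambda^2-i\lambda)+E_2+\lambda^{-1}E_3+\cdots,
\]
whose coefficients are those of the formal WKB solution which is regular and non-zero at $z=0$.

To compute them, let $F=p\psi_0'/\psi_0$, so that $pF'+F^2+\sigma^2=p(\lambda^2-2z)$. Inserting $F=i\lambda f+F_1+\lambda^{-1}F_2+\cdots$ gives
\[
 2fF_1=P-pf',\qquad2ifF_2=-E_2-J,\qquad E_3=-(pF_2'+2F_1F_2)|_{z=0},
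\]
where $J=pF_1'+F_1^2+2zp=J_0+J_1z+J_2z^2+O(z^3)$. We find
\begin{gather*}
 F_1=-\tfrac P3+\bigl(\tfrac12+\tfrac{7P}{36}\bigr)z+\bigl(\tfrac12-\tfrac{13P}{108}\bigr)z^2+\tfrac{11P}{144}z^3+O(z^4),\\
 J_0=\tfrac P2+\tfrac{11P^2}{36},\qquad J_1=\tfrac{8P}3-\tfrac{10P^2}{27},\qquad J_2=-\tfrac14-\tfrac P3+\tfrac{25P^2}{72}.
\end{gather*}
Thus $E_2=-J_0$ and $E_3=-\frac{iP}2(J_2-J_1)$. Taking the square root,
\[
 \frac{\sigma_0}\nu=\lambda-\frac i2-\frac1\lambda\Bigl(\frac18+\frac{11P}{72}\Bigr)+\frac{iP(582-155P)}{864\lambda^2}+O(\lambda^{-3}).\qedhere
\]
\end{proof}

For $P=1/3$, the last coefficient agrees with the Schwarzschild value in \cite{DO}.

For a spherical harmonic $\mathsf Y$ of degree $\ell$, the tensor $h=\star d(r\psi_0)\otimes_s\star d\mathsf Y$ solves the linearized Einstein equation. Here the two Hodge stars are those of the $(t_*,r)$-plane and of $\Sph^2$. Moreover, $\Psi(h)$ is a non-zero multiple of $\nabla^2(r\psi_0)(\mathsf l,\mathsf l)\,\nabla^2\mathsf Y(\mathsf m,\mathsf m)$; see \cite{GS,Nol}. If it vanished, $r\psi_0$ would be affine in $r$ along outgoing null rays. It would then be an outgoing wave at the event horizon, which is not smooth there since $\Re\sigma_0\neq0$. So $\Psi(h)\neq0$.

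By Theorem~\ref{ThmLin}(1) for the gauge wave operator on 1-forms, we can add a Lie derivative to $h$ so that $D_{g_{b_0}}\Upsilon(h)=0$. The result is a generalized mode with frequency $\sigma_0$. We obtain such modes $h_m$, $|m|\le\ell$, with azimuthal number $m$ about any given axis, and with $\Psi(h_m)\neq0$.

We now fix the following, all depending only on $b_0$:
\begin{itemize}
\item $\ell\ge20$ so large that $\Re\sigma_0>0$ and $\beta_0:=-\Im\sigma_0\in(\nu/4,\nu/2)$;
\item $\beta\in(\beta_0,\min(\nu/2,\beta_0+\alpha/2))$, with no resonance of $L_{b_0}$ on $\Im\sigma=-\beta$;
\item a small closed disc $\bD\subset\{\Re\sigma>0,\ -\beta<\Im\sigma<\alpha-\beta\}$ centered at $\sigma_0$ and containing no other resonance of $L_{b_0}$.
\end{itemize}

\subsection{Modes on a dynamical background}

\begin{prop}\label{PropModes}
For $b$ near $b_0$, there is a $(2\ell+1)$-dimensional space $\cZ_b$ of linearized solutions on $g_b$, on which $\Psi$ is injective. Its elements are sums of generalized modes with frequencies in $\bD$ and azimuthal numbers $|m|\le\ell$. It has the following property. Let $g$ solve \eqref{EqEin} with $g-g_b=O(e^{-2\alpha t_*})$. Then for some $T$ there is a linear map $h\mapsto\dot g_h$ from $\cZ_b$ to solutions of the linearization of \eqref{EqEin} at $g$ on $t_*\ge T$, such that
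\[
 \dot g_h-h=O(e^{-\beta t_*}).
\]
\end{prop}

\begin{proof}
Replacing $t_*$ by $t_*-T$, we can make $g-g_b$ as small as we wish. Let $\cS(g)$ be the space of smooth linearized solutions $\dot g$ on $\cE$ with $D_g\Upsilon(\dot g)=0$. They satisfy $L_g\dot g=0$. Choose $\rho_0<\rho_1<\dots<\rho_N=\beta$ with $\rho_j-\rho_{j-1}\le\alpha$, with $\rho_0$ as in Theorem~\ref{ThmLin}(3), and with no resonances of $L_{b_0}$ on the lines $\Im\sigma=-\rho_j$. We arrange that $\bD$ lies in the last strip.

Let $\cS_j\subset\cS(g)$ consist of the solutions which are $O(e^{-\rho_jt_*})$, so $\cS_0=\cS(g)$. Let $\cN_{b,j}$ be the space of resonant states of $L_b$ in the strip $-\rho_j<\Im\sigma<-\rho_{j-1}$ which satisfy $D_{g_b}\Upsilon=0$. Put $\cN_b=\bigoplus_j\cN_{b,j}$.

If $\dot g\in\cS_{j-1}$, then $L_b\dot g=O(e^{-\rho_jt_*})$. Cut off near $t_*=0$, take the Fourier transform in $t_*$, and shift the contour using Theorem~\ref{ThmLin}(2). This gives $\dot g=h+O(e^{-\rho_jt_*})$, with $h$ a sum of resonant states in the $j$-th strip. Since $D_{g_b}\Upsilon(h)=O(e^{-\rho_jt_*})$, we have $h\in\cN_{b,j}$. We thus have injections
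\begin{equation}\label{EqInj}
 \cS_{j-1}/\cS_j\hookrightarrow\cN_{b,j}.
\end{equation}
The same argument shows that each seminorm of $e^{\beta t_*}\dot g$, for $\dot g\in\cS_N$, is bounded by a seminorm of its Cauchy data. This bound is uniform in $g$.

The spaces of resonant states are continuous in $b$, so $\dim\cN_b\le\dim\cN_{b_0}$. We claim that $\dim\cS(g)/\cS_N\ge\dim\cN_{b_0}$ once $b-b_0$ and $g-g_b$ are small. Otherwise, take a sequence of counterexamples $g_k\to g_{b_0}$. By Lemma~\ref{LemCon}(3), there are linear maps $\cN_{b_0}\to\cS(g_k)$, $h\mapsto h_k$, such that the Cauchy data of $h_k$ converge to those of $h$. (Keep the linearized lapse and shift of $h$, and determine their time derivatives from the gauge condition.) For each $k$, some $h$ of unit norm has $h_k\in\cS_N$. By the uniform bound, a subsequential limit is a non-zero element of $\cN_{b_0}$ which is $O(e^{-\beta t_*})$. This is impossible.

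Hence all maps \eqref{EqInj} are bijective, and $\dim\cN_b=\dim\cN_{b_0}$. The latter implies that $\cN_b\to\cN_{b_0}$ as $b\to b_0$. Approximate $h_m$ by elements of $\cN_b$, and project onto frequencies in $\bD$ and azimuthal number $m$ about $\mathbf a$. The resulting $2\ell+1$ elements have $\Psi\neq0$; let $\cZ_b$ be their span. The bijection \eqref{EqInj} for $j=N$ gives $\dot g_h$.
\end{proof}

Solving the gauge-fixed equations in $r$, as in Proposition~\ref{PropS}, we extend $h$ to $r>r_C$ and $\dot g_h$ to $r\ge r_1$. The asymptotics are unchanged.

\subsection{Transmission to the Cauchy horizon}

\begin{prop}\label{PropTrans}
Let $b$ be near $b_0$ with $a\neq0$, and let $0\neq h\in\cZ_b$. Then, uniformly for $\sv\ge0$ as $r\to r_C$,
\[
 \Psi(h)=\sum_{\sigma,j,m}e^{-i\sigma\sv}\sv^je^{im\phi}\,T_{\sigma jm}(\theta)+O(r-r_C).
\]
The sum is finite, with $\sigma\in\bD$. The functions $T_{\sigma jm}$ are real analytic on $(0,\pi)$, and not all of them vanish.
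\end{prop}

\begin{proof}
In ingoing coordinates, the Teukolsky equation \cite{STU} reads
\begin{equation}\label{EqTeu}
 \Delta\pa_r^2\Psi-(\Delta'+2i\mathbf K)\pa_r\Psi+\bigl(3i\mathbf K'+\tfrac12\Delta''-\mathbf A\bigr)\Psi=0 .
\end{equation}
Here $\mathbf K=i(1+\Lambda a^2/3)\bigl((r^2+a^2)\pa_\sv+a\pa_\phi\bigr)$, and primes denote $r$-derivatives. The angular operator $\mathbf A$ is independent of $r$ and commutes with $\pa_\sv,\pa_\phi$. It is of second order in $\theta$, with analytic coefficients and non-vanishing leading coefficient.

Let $\cV$ be the space of solutions which are sums of generalized modes with frequencies in $\bD$ and $|m|\le\ell$, and which are smooth across both future horizons in a regular frame. It contains $\Psi(h)\neq0$. It is finite-dimensional by Theorem~\ref{ThmLin}(1), and invariant under $\pa_\sv,\pa_\phi,\mathbf A$. In particular, its elements are annihilated by a polynomial in $\mathbf A$.

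On $\cV$, equation \eqref{EqTeu} is a Fuchsian system. On a joint eigenvector, its exponents at a root $r_j$ of $\Delta$ are $0$ and $2+\mu_j$, where $\mu_j=2i\mathbf K(r_j)/\Delta'(r_j)$. By the residue theorem, $\sum_j\mu_j=0$. As $a\to0$, we have $\mu_C\to0$. On the other hand, $\Im\mu_e$ and $\Im\mu_c$ stay away from $0$, since $\Re\sigma>0$ on $\bD$. Thus each $\Psi\in\cV$ equals $T\Psi+O(r-r_C)$, where the linear map $T$ commutes with $\pa_\sv,\pa_\phi,\mathbf A$. The coefficients of $T\Psi$ solve analytic ordinary differential equations in $\theta$, so they are analytic. It remains to show that $T$ is injective.

If not, $\ker T$ contains a joint eigenvector. Its radial part $R(r)$ solves \eqref{EqTeu} with $\mathbf K$ a quadratic polynomial and $\mathbf A$ a constant. It is the Frobenius solution with exponent $2+\mu_C$ at $r_C$, with exponent $0$ at $r_e$, and with exponent $2+\mu_c$ at $r_c$. The substitution $R=r^3\tilde R(1/r)$ shows that $r=\infty$ is a regular point, so the monodromy there is trivial.

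Being an eigenvector of the monodromy around three of the four singular points, $R$ is also one around $r_n$. The product of the four eigenvalues is $1$. So either $\mu_C+\mu_c\in\mathbb Z$, or $\mu_C+\mu_c+\mu_n=-\mu_e\in\mathbb Z$. For small $a$, neither number is real. This is a contradiction.
\end{proof}

\section{Generic inextendibility}\label{SecProof}

We now prove Theorem~\ref{ThmMain}(2). Take $b_*$ so close to $b_0$ that Propositions~\ref{PropModes} and~\ref{PropTrans} hold for all $b$ near $b_*$, and that for these $b$
\begin{equation}\label{EqKappa}
 \frac{\beta}{1+9\beta/(2\kappa)}>\max_{\sigma\in\bD}(-\Im\sigma).
\end{equation}
This is possible since $\kappa\to\infty$ as $a\to0$. Choose $\cU$ so small that the preceding results apply in both time directions. By Lemma~\ref{LemExt} and Baire's theorem, it suffices to show that each $\cF(\Gamma,n)$ has empty interior.

Suppose that $d$ is an interior point. By Lemma~\ref{LemCon}(4), we may assume that $d$ has no KIDs. Let $\mathcal O$ be as in Proposition~\ref{PropRad}. Let $g$ be the exterior solution at the corresponding end, and let $b=b_+(d)$.

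\emph{Step 1: exciting a mode.} Let $\dot g$ lie in the real span of the real and imaginary parts of the $\dot g_h$, $h\in\cZ_b$. We impose three sets of real linear conditions on $\dot g$.

First, a slice $\{t_*=T\}$ of $\cE$, slightly shortened, extends to a spacelike Cauchy surface of $\cM(d)$ \cite{BS}. Its complement there has at most two components. Cut off the data of $\dot g$ outside the shortened slice. Under at most $20$ conditions, Lemma~\ref{LemCon}(2) corrects the result to a global solution of the linearized constraints. Evolving it back to $\Sigma$ and using Lemma~\ref{LemCon}(1), we obtain a smooth curve $d_\lambda$ through $d$ with this tangent. For small $\lambda$ it lies in $\cF(\Gamma,n)$. Let $g_\lambda$ be the exterior solutions given by Theorem~\ref{ThmHV}. For large $t_*$ we have
\[
 \pa_\lambda g_\lambda|_{\lambda=0}=\dot g+\cL_\xi g,
\]
and the vector field $\xi$ can be chosen linearly in $\dot g$.

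Second, we require $\pa_\lambda b_+|_{\lambda=0}=0$, which is $4$ conditions. Since $\beta-\alpha>2\alpha$, it follows that $\cL_\xi g=O(e^{-2\alpha t_*})$.

Third, $(\xi,\nabla\xi)$ solves the Killing transport equations with a source determined by $\cL_\xi g$. Along a $t_*$-line, these form a $10$-dimensional linear system whose coefficients converge exponentially. It has a particular solution, linear in the source, which decays at a rate $\alpha'\in(3\alpha/2,2\alpha)$. So under at most $10$ conditions $\xi$ decays at this rate on the line. By transport along the slices, it then does so everywhere.

Pull back $g_\lambda$ by the time $-\lambda$ flow of $\xi$, cut off to large $t_*$, and define $S_\lambda$ using the new coordinates. Then $S_0=S$, Proposition~\ref{PropS}(1) still holds, and $\pa_\lambda g_\lambda|_{\lambda=0}=\dot g$ for large $t_*$.

We have imposed at most $34<2\ell+1$ conditions. Hence there is $0\neq h\in\cZ_b$ such that both $\Re\dot g_h$ and $\Im\dot g_h$ arise from curves in this way.

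\emph{Step 2: the linearized radiation vanishes over $\mathcal O$.} Along either curve, $\pa_\lambda\Phi$ and $\pa_\lambda^2\Phi$ are bounded on $S$, with all derivatives. Two applications of Lemma~\ref{LemLinInt} give $\pa_\lambda Z,\pa_\lambda^2Z\in\cK^0$, uniformly in $\lambda$. Apply Taylor's formula with $\lambda$ a small multiple of $e^{-s/2}$ to \eqref{EqNoRad}. This gives $\pa_\lambda X|_{\lambda=0}=O(e^{-s/2+\delta s})$ over $\mathcal O$, for all $\delta>0$.

Let $\dot Z$ be the linearized double null variables of $\dot g_h$. Interpolating the last bound with $\dot Z\in\cK^0$, we obtain
\begin{equation}\label{EqXdot}
 |\dot X|+|\pa_v\dot X|\lesssim e^{-s/3}\quad\text{in }\cW\cap\{y\in\mathcal O\}.
\end{equation}

\emph{Step 3: comparison with the mode.} Let $\dot Z_h$ be the linearized double null variables of $h$ on $g_b$. Lemma~\ref{LemLinInt} gives $\dot Z_h\in\cK^{\beta-\alpha}$. By \eqref{EqTail},
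\[
 D_Z\mathscr E(\dot Z-\dot Z_h)=(D_{Z^+}\mathscr E-D_Z\mathscr E)\dot Z_h\in\cK^\beta .
\]
On $S$, the difference $\dot\Phi-\dot\Phi_h$ is $O(e^{-\beta\tau})$ by Proposition~\ref{PropModes}. Hence $\dot Z-\dot Z_h\in\cK^\beta$. Combine this with \eqref{EqXdot} and the linearization of \eqref{EqRiccati}. Over $\mathcal O$, the linearization of $R(L,e_A,L,e_B)$ for $h$ is then $O(e^{-s/3}+e^{-\beta\tau+\delta s})$.

We translate this into a bound on $\Psi(h)$. The vector fields $\mathsf l/V$ and $\mathsf m$, after a change of phase of $\mathsf m$, are smooth at the bifurcation sphere and equivariant under the flow of $K$. So, relative to the frame $(L,\ul L,\Omega e_A)$, the vector $\mathsf l$ is a bounded multiple of $L$ up to $O(\varrho)$. Likewise $\Omega\mathsf m$ is a bounded combination of the $\Omega e_A$ up to $O(\varrho)$. Also $\Omega^2W=O(\varrho^2)$ for $g_b$. Therefore $\Psi(h)$ is a bounded combination of the components just estimated, up to $O(\varrho|\dot Z_h|)$. Thus
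\[
 \Psi(h)=O\bigl(e^{-s/3}+e^{-\beta\tau+\delta s}\bigr)\quad\text{in }\cW\cap\{y\in\mathcal O\}.
\]

\emph{Step 4: contradiction.} Evaluate this on $s=3\beta\tau$. By \eqref{EqKdSSmooth}, we have there
\[
 \sv=\tau+\frac{3s}{2\kappa}+O(1)=\Bigl(1+\frac{9\beta}{2\kappa}\Bigr)\tau+O(1).
\]
Moreover, both $r-r_C$ and the distance of $(\theta,\phi-\varpi\sv)$ from its limit are $O(e^{-3\beta\tau})$. Write $\phi'=\phi-\varpi\sv$. Proposition~\ref{PropTrans} and \eqref{EqKappa} now give
\[
 \sum_{\sigma,j,m}e^{-i(\sigma-m\varpi)\sv}\sv^je^{im\phi'}T_{\sigma jm}(\theta)=O(e^{-\beta'\sv})
\]
for $(\theta,\phi')$ in a non-empty open set, with some $\beta'>\max_\bD(-\Im\sigma)$.

An exponential polynomial which decays faster than each of its terms is zero. The functions $e^{-i(\sigma-m\varpi)\sv}\sv^je^{im\phi'}$ are linearly independent, also when $\phi'$ is restricted to an interval. So every $T_{\sigma jm}$ vanishes on an interval, and hence identically. This contradicts Proposition~\ref{PropTrans}, and Theorem~\ref{ThmMain} is proved. \qed

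\end{document}
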